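\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The Dirichlet--Neumann gap]{Differences between Neumann and Dirichlet counting functions on Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Laplacian on a bounded Lipschitz domain $\Omega\subset\R^d$, $d\ge2$, and the number of Neumann eigenvalues below $\lambda$ in excess of the Dirichlet ones. Weyl's conjecture predicts that this excess is asymptotic to an explicit multiple of $|\partial\Omega|\lambda^{(d-1)/2}$. The previously known general lower bound is of order $\lambda^{(d-3)/2}$.

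We prove that the excess is asymptotically at least one half of the predicted value, for every Lipschitz domain and with no assumption on its billiard. It follows that the Neumann and Dirichlet eigenvalues satisfy $\mu_{n+\lfloor c_dn^{1-1/d}\rfloor}<\lambda_n$ for all large $n$, with an explicit $c_d$ and $c_2=1$. If the periodic billiard orbits have measure zero, we obtain the full predicted constant.

The proof computes the second moments of the scattering amplitudes of billiard chords, which resemble the directed edges of a quantum graph.
\end{abstract}

\maketitle

\section{Introduction}

The comparison of the Neumann eigenvalues $\mu_n$ and the Dirichlet eigenvalues $\lambda_n$ of a Euclidean domain has a long history. Payne \cite{Pa} proved $\mu_{n+2}<\lambda_n$ for smooth convex planar domains. Levine and Weinberger \cite{LW} proved $\mu_{n+d}\le\lambda_n$ for convex domains in $\R^d$, and asked how far the shift of the index can be generalized and increased. Friedlander \cite{Fr} and Filonov \cite{Fi} obtained the shift $1$ for general domains, and Rohleder \cite{Ro} obtained the shift $2$ for simply connected planar domains.

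For large $n$ the shift should grow like $n^{1-1/d}$. Equivalently, the two counting functions should differ by a quantity of order $\lambda^{(d-1)/2}$. This follows from Ivrii's two-term Weyl law \cite{Iv} when the boundary is smooth and the periodic billiard orbits have measure zero. Whether the latter condition always holds is a well-known open problem. Without these hypotheses, Safarov and Filonov \cite{SF} obtained a lower bound of order $\lambda^{(d-3)/2}$. Freitas and Gama \cite{FG} obtained the shift $n^{1-1/d}$ for a restricted class of domains, and the shift $n^{1-3/d}$ for Lipschitz domains in dimension $d\ge4$. To our knowledge, it has been open whether the difference of the counting functions tends to infinity for every Lipschitz domain in $\R^2$ or $\R^3$. The two-term asymptotics available for Lipschitz domains concern averaged quantities, namely heat traces \cite{Br} and Riesz means \cite{FL}.

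In the current paper we prove the lower bound of the correct order for all Lipschitz domains (Theorem \ref{thm:main}). We deduce a domain-independent shift of the index (Theorem \ref{thm:index}) and show that the bound is sharp (Theorem \ref{thm:sharp}).

A related problem is studied in the work of Band, Schanz and Sofer \cite{BSS} on the Robin--Neumann gaps of metric graphs, which followed \cite{RWY}. They move the eigenvalues along a Robin family and describe the resulting spectral shift through a unitary scattering matrix. They evaluate its mean by showing that the scattering amplitudes of the directed edges have equal mean squares and are uncorrelated \cite[Theorem 1.4]{BSS}. Like them, we view the gap as a spectral shift along a Robin family, and our moment computation resembles theirs, with chords as edges and boundary points as vertices. The average over the spectrum is replaced by an average over the scattering channels at one fixed energy. This is what produces a bound for every large $\lambda$.

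Several other ingredients have predecessors. Unitary boundary operators which quantize the billiard map go back to Bogomolny \cite{Bo} and to Doron and Smilansky \cite{DS}. For piecewise smooth domains, an Egorov theorem on the boundary appears in \cite{HZ}. For smooth domains, the Cayley transform of the Dirichlet-to-Neumann map was used to count eigenvalues in \cite{HI}, and the contribution of periodic orbits to the Weyl law is described in \cite{SV}. These works use microlocal analysis, which requires smoothness. We work instead with Hilbert--Schmidt norms, for which differentiability of the boundary almost everywhere is enough.

\subsection{Basic definitions and notations}

Throughout, $\Omega\subset\R^d$, $d\geq2$, is a bounded Lipschitz domain. We write $\Gamma=\partial\Omega$, $dS$ for the surface measure, and $|\Gamma|$ for its total mass. The outward unit normal $\nu(y)$ and the tangent space $T_y=\nu(y)^\perp$ exist for almost every $y\in\Gamma$. The volume of the unit ball in $\R^m$ is $v_m$. Inner products are linear in the first argument.

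The Neumann and Dirichlet eigenvalues are $0=\mu_1\le\mu_2\le\dots$ and $\lambda_1\le\lambda_2\le\dots$. Our object of study is the \emph{Dirichlet--Neumann gap}
\[
\D(\lambda):=\#\{n:\mu_n<\lambda\}-\#\{n:\lambda_n\le\lambda\}.
\]
The value predicted for it by Weyl's conjecture is
\[
W(\lambda):=\frac{v_{d-1}|\Gamma|}{2(2\pi)^{d-1}}\,\lambda^{(d-1)/2}.
\]

On each $T_y$ we use the measure $d'\xi:=(2\pi)^{1-d}d\xi$. Set
\[
\mathcal P:=\{(y,\xi):y\in\Gamma,\ \xi\in T_y\},\qquad H:=\{(y,\xi)\in\mathcal P:|\xi|<1\},
\]
with the measure $dS(y)\,d'\xi$. Thus $W(k^2)=\frac12|H|k^{d-1}$.

A point $(y,\xi)\in H$ determines the inward direction $\omega=\xi-\sqrt{1-|\xi|^2}\,\nu(y)$. Let $x$ be the first point at which the ray $y+s\omega$, $s>0$, meets $\Gamma$. The \emph{billiard map} is $\beta(y,\xi):=(x,\xi')$, where $\xi'$ is the projection of $\omega$ to $T_x$. It is defined almost everywhere and preserves the measure (Subsection \ref{sub:geo}). We denote the proportion of its periodic points by
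\[
\varpi(\Omega):=\frac{|\{z\in H:\beta^m z=z\text{ for some }m\ge1\}|}{|H|}\in[0,1].
\]

\subsection{Main results}

\begin{thm}\label{thm:main}
For every bounded Lipschitz domain $\Omega\subset\R^d$, $d\ge2$,
\begin{equation}\label{eq:main}
\liminf_{\lambda\to\infty}\frac{\D(\lambda)}{W(\lambda)}\ \ge\ 1-\frac{\varpi(\Omega)}2\ \ge\ \frac12 .
\end{equation}
In particular, there is $c(\Omega)>0$ such that $\D(\lambda)\ge c(\Omega)\lambda^{(d-1)/2}$ for all $\lambda>0$.
\end{thm}

In terms of eigenvalues, this gives a shift of the index which depends only on the dimension.

\begin{thm}\label{thm:index}
Let $c_d:=\frac14\,d\,v_{d-1}v_d^{2/d-1}$. For every bounded Lipschitz domain $\Omega\subset\R^d$ there is $n_0(\Omega)$ such that
\[
\mu_{n+\lfloor c_dn^{1-1/d}\rfloor}<\lambda_n\qquad\text{for all }n\ge n_0(\Omega).
\]
In the plane this reads $\mu_{n+\lfloor\sqrt n\rfloor}<\lambda_n$.
\end{thm}

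In particular, on any Lipschitz domain the Levine--Weinberger inequality $\mu_{n+d}\le\lambda_n$ has at most finitely many exceptions. The next theorem shows that the order in \eqref{eq:main} is always sharp, and that the constant is sharp when $\varpi=0$.

\begin{thm}\label{thm:sharp}
For every bounded Lipschitz domain, $\liminf_{\lambda\to\infty}\D(\lambda)/W(\lambda)\le1$. If $\varpi(\Omega)=0$, then this lower limit equals $1$, and
\begin{equation}\label{eq:L1}
\frac1\Lambda\int_0^\Lambda|\D(\lambda)-W(\lambda)|\,d\lambda=o(W(\Lambda)),\qquad\Lambda\to\infty .
\end{equation}
\end{thm}

\begin{rem}
Every Lipschitz polyhedron has $\varpi=0$. Indeed, unfold a periodic orbit along its sequence of faces. Its direction is fixed by the linear part of the resulting isometry. If that linear part is the identity, the direction is parallel to the translation vector. So the periodic directions lie in countably many null sets.
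\end{rem}

The paper is organized as follows. Section \ref{sec:tools} collects the tools. Section \ref{sec:prop} follows a wave emitted at one boundary point to the far end of its chords. Section \ref{sec:moments} uses this to compute the second moments of the scattering amplitudes. Theorem \ref{thm:main} is proven in Section \ref{sec:main}, and Theorems \ref{thm:index} and \ref{thm:sharp} in Section \ref{sec:cor}. Section \ref{sec:disc} lists what remains open.

\section{Review of tools and methods for proofs}\label{sec:tools}

\subsection{Expressing the gap via a scattering operator}

Fix $k>0$ and set $q(u):=\int_\Omega(|\nabla u|^2-k^2|u|^2)$. Let $\mathcal S_k$ be the space of those $u\in H^1(\Omega)$ which solve $\Delta u+k^2u=0$ and whose weak normal derivative lies in $L^2(\Gamma)$. That is,
\begin{equation}\label{eq:weak}
\int_\Omega(\nabla u\cdot\nabla\bar\phi-k^2u\bar\phi)=\int_\Gamma\partial_\nu u\,\bar\phi\,dS\qquad\text{for all }\phi\in H^1(\Omega).
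\end{equation}
If $u|_\Gamma=\partial_\nu u=0$, then $u=0$, because its extension by zero is a compactly supported solution on $\R^d$.

Let $T$ be a bounded self-adjoint operator on $L^2(\Gamma)$ with $T\ge\eps>0$. The \emph{departing} and \emph{arriving amplitudes} of $u\in\mathcal S_k$ are
\begin{equation}\label{eq:amp}
a_\pm(u):=\tfrac12\big(T^{1/2}u|_\Gamma\pm ik^{-1}T^{-1/2}\partial_\nu u\big).
\end{equation}

\begin{lem}\label{lem:U}
The maps $a_\pm:\mathcal S_k\to L^2(\Gamma)$ are bijective, and $U:=a_-a_+^{-1}$ is unitary. If $\Pi$ is the spectral projection of $U$ on the open arc $\{e^{i\theta}:0<\theta<\pi\}$, then
\[
\D(k^2)\ge\operatorname{rank}\Pi .
\]
\end{lem}

\begin{proof}
By \eqref{eq:weak}, $\langle a_+-a_-,a_++a_-\rangle=ik^{-1}q(u)$. Taking real and imaginary parts,
\begin{equation}\label{eq:flux}
\|a_+\|=\|a_-\|,\qquad q(u)=-2k\operatorname{Im}\langle a_-,a_+\rangle .
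\end{equation}
If one amplitude vanishes then both do, and so $u=0$. The equation $a_\pm(u)=f$ is the boundary condition $\partial_\nu u=\pm ik(Tu-2T^{1/2}f)$. Its weak form is a compact perturbation of a coercive problem on $H^1(\Omega)$, so uniqueness implies existence. Hence $U$ is well defined and unitary.

We finish with Filonov's argument \cite{Fi}. Let $V$ be a finite-dimensional subspace of $a_+^{-1}(\operatorname{Ran}\Pi)$. By \eqref{eq:flux}, $q$ is negative definite on $V$. Let $E$ be the span of the Dirichlet eigenfunctions with $\lambda_n\le k^2$. By \eqref{eq:weak}, $q$ vanishes on $E\cap V$, so the sum $E+V$ is direct. Also by \eqref{eq:weak},
\[
q(\phi+u)=q(\phi)+q(u)\le0\qquad(\phi\in E,\ u\in V).
\]

Suppose that $\#\{\mu_n<k^2\}<\dim E+\dim V$. Then some nonzero $w=\phi+u$ is orthogonal to all Neumann eigenfunctions with $\mu_n<k^2$. This forces $q(w)=0$, and $w$ is a Neumann eigenfunction with eigenvalue $k^2$. It also forces $u=0$, so $w|_\Gamma=0$. Thus $w=0$, a contradiction.
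\end{proof}

\begin{rem}
The equation $Ua_+=e^{i\theta}a_+$ is the nonlocal Robin condition $\partial_\nu u+\sigma kTu=0$ with $\sigma=\tan(\theta/2)$. So $\Pi$ counts the Robin eigenvalue curves which cross the level $k^2$ as $\sigma$ runs from $0$ to $\infty$. This is the analogue of the spectral shift in \cite[Section 8]{BSS}.
\end{rem}

\subsection{Regular points and the billiard map}\label{sub:geo}

We call $y\in\Gamma$ \emph{regular} if a local graph function of $\Gamma$ is differentiable at $y$ and its gradient has a Lebesgue point there. Almost every point is regular. We have $S(\Gamma\cap B(x,r))\le Cr^{d-1}$ for all $x$ and $r$. This and the definition give the following properties at a regular point $y$.

\begin{enumerate}
\item[(R1)] For each $\delta>0$ there is $r_0>0$ such that, for unit $\omega$ and $0<s\le r_0$, the point $y+s\omega$ lies in $\Omega$ if $\omega\cdot\nu(y)\le-\delta$, and outside $\overline\Omega$ if $\omega\cdot\nu(y)\ge\delta$.
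\item[(R2)] If $F$ is continuous on $\R^d$ and $F(z)=O((1+|z|)^{-d})$, then as $k\to\infty$
\[
k^{d-1}\int_\Gamma F(k(x-y))\,dS(x)\to\int_{T_y}F .
\]
\item[(R3)] $k^{d-1}\int_\Gamma|\nu(x)-\nu(y)|(1+k|x-y|)^{-d}\,dS(x)\to0$.
\end{enumerate}

Fix a regular $y$. For $x\in\Gamma\setminus\{y\}$ put $\omega(x):=(x-y)/|x-y|$, let $\xi_y(x)$ be the projection of $\omega(x)$ to $T_x$, and put $\kappa(x):=\omega(x)\cdot\nu(x)$. For an inward direction $\omega$ put $\kappa_y(\omega):=-\omega\cdot\nu(y)$. We identify inward directions with points $\xi$ of the unit ball of $T_y$. Then $\kappa_y=\sqrt{1-|\xi|^2}$ and $d\xi=\kappa_y\,d\omega$.

The map $x\mapsto\omega(x)$ is locally Lipschitz, with Jacobian $|\kappa(x)||x-y|^{1-d}$. By the area formula, for almost every inward $\omega$ the ray from $y$ first meets $\Gamma$ at a regular point $x$ with $\kappa(x)>0$. Let $V_y$ be the set of these points. By the same formula,
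\begin{equation}\label{eq:E}
(E_yG)(x):=(2\pi i)^{-\frac{d-1}2}\,\mathbf 1_{V_y}(x)\,\frac{\sqrt{\kappa(x)\kappa_y(\omega(x))}}{|x-y|^{(d-1)/2}}\,G(\omega(x))
\end{equation}
defines an isometry $E_y:L^2(\{|\xi|<1\},d'\xi)\to L^2(\Gamma)$.

Next apply the area formula to orthogonal projections of $\Gamma$. Almost every oriented line meets $\Gamma$ in finitely many points, all regular and transversal. By (R1) these are alternately entry and exit points. The measure $dS\,d\xi=|\omega\cdot\nu|\,dS\,d\omega$ is the measure on lines times the counting measure on entry points, and equally on exit points. Since $\beta$ sends an entry point to the following exit point, it is a measure-preserving bijection modulo null sets.

Clearly $\beta$ has no fixed points. If $\beta^2z=z$, then the chord of $z$ is reflected onto itself, so $\beta z\in\{\xi=0\}$. Therefore
\begin{equation}\label{eq:short}
\text{almost every periodic point has minimal period at least }3 .
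\end{equation}

\subsection{Local operators on the boundary}

For a Schwartz function $g$ on $\R^d$ and a regular point $y$, set
\[
f^g_{y}(x):=k^{\frac{d-1}2}g(k(x-y)),\qquad \hat g_y(\xi):=\int_{T_y}g(z)e^{-i\xi\cdot z}\,dz\quad(\xi\in T_y).
\]
By (R2), $\|f_y^g\|_{L^2(\Gamma)}\to\|\hat g_y\|_{L^2(d'\xi)}$ as $k\to\infty$.

For a family $f=(f_k)$ in $L^2(\Gamma)$ and $G\in L^2(T_y,d'\xi)$, we write $f\sim_yG$ if for every $\delta>0$ there is a Schwartz function $g$ with
\[
\|\hat g_y-G\|<\delta,\qquad\limsup_{k\to\infty}\|f_k-f_y^g\|<\delta .
\]
This relation is linear, and it implies $\|f_k\|\to\|G\|$.

Let $\K$ be the space of finite sums $K(y,z)=\sum_j\phi_j(y)g_j(z)$, with $\phi_j\in C(\Gamma)$ and $g_j$ Schwartz. Define an operator on $L^2(\Gamma)$, and its symbol on $\mathcal P$, by
\begin{gather*}
\Op(K)f(x):=k^{d-1}\int_\Gamma K(y,k(x-y))f(y)\,dS(y),\\
\sigma_K(y,\xi):=\int_{T_y}K(y,z)e^{-i\xi\cdot z}\,dz .
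\end{gather*}
By Schur's test, $\|\Op(K)\|\le C_K$ uniformly in $k$. Also $\|\Op(K)\|_{HS}^2\le C_Kk^{d-1}$. The Gaussian gives a self-adjoint operator
\[
A:=\Op\big((2\pi)^{-\frac{d-1}2}e^{-|z|^2/2}\big),\qquad\text{with symbol }e^{-|\xi|^2/2}.
\]

\begin{lem}\label{lem:local}
Let $y$ be regular, $K\in\K$ and $\Phi\in C(\R)$. Put $s_y(x):=e^{ik|x-y|}$.
\begin{enumerate}
\item[(a)] If $f\sim_yG$, then $\Op(K)f\sim_y\sigma_K(y,\cdot)G$ and $\Phi(A)f\sim_y\Phi(e^{-|\xi|^2/2})G$.
\item[(b)] For $B\in L^2(\Gamma)$, up to errors tending to zero in $L^2(\Gamma)$,
\[
\Op(K)(s_yB)=\sigma_K(x,\xi_y(x))\,s_yB,\qquad \Phi(A)(s_yB)=\Phi(e^{-|\xi_y(x)|^2/2})\,s_yB .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The statements about $\Phi(A)$ follow from those about $\Op(K)$ by polynomial approximation. By the uniform bound on $\Op(K)$, we may assume that $f=f^g_y$ and that $B$ is continuous.

(a) The function $z\mapsto k^{-(d-1)/2}\Op(K)f^g_y(y+z/k)$ is defined on all of $\R^d$. These functions are equicontinuous and uniformly $O((1+|z|)^{-d})$. By (R2) they converge, hence locally uniformly, to the Schwartz function
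\[
h(z)=\int_{T_y}K(y,z-z')g(z')\,dz' .
\]
Thus $\|\Op(K)f^g_y-f^h_y\|\to0$, and $\hat h_y=\sigma_K(y,\cdot)\hat g_y$.

(b) Let $x\ne y$ be regular. We have $k(|x+z/k-y|-|x-y|)\to\omega(x)\cdot z$ locally uniformly in $z$. By (R2) at $x$,
\[
\overline{s_y(x)}\,\Op(K)(s_yB)(x)\to B(x)\int_{T_x}K(x,-z)e^{i\omega(x)\cdot z}\,dz=B(x)\,\sigma_K(x,\xi_y(x)).
\]
The left side is uniformly bounded, so it also converges in $L^2(\Gamma)$.
\end{proof}

We can now choose $T$. For $0<\eps<1$ let $t_\eps:\R\to[\eps,1]$ be a continuous function with
\[
t_\eps(e^{-|\xi|^2/2})=\max\big\{\eps,\sqrt{(1-|\xi|^2)_+}\big\}.
\]
From now on $T:=t_\eps(A)$, and $U=U_{k,\eps}$ is the corresponding operator of Lemma \ref{lem:U}. By Lemma \ref{lem:local}, $T$ multiplies a wave by the cosine of its angle of incidence whenever that cosine exceeds $\eps$. With this choice, \eqref{eq:amp} separates departing waves from arriving ones.

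\subsection{Averaging over the channels}\label{sub:avg}

Fix any sequence $k_j\to\infty$ and a free ultrafilter on $\mathbb N$. For a bounded family of numbers $x_{k,\eps}$, let $\Lim x_{k,\eps}$ be the ultralimit along $k=k_j$, followed by the ultralimit along $\eps=1/i$. The functional $\Lim$ is linear and positive. It equals $x_0$ whenever $\lim_{\eps\to0}\limsup_{k\to\infty}|x_{k,\eps}-x_0|=0$.

Consider families $X=(X_{k,\eps})$ of operators on $L^2(\Gamma)$ with $\|X\|_{HS}^2=O(k^{d-1})$, uniformly in $\eps$. Set
\[
\langle X,Y\rangle:=\Lim k^{1-d}\tr(Y^*X).
\]
Let $\mathfrak H$ be the Hilbert space obtained by dividing out the null vectors and completing. The map $X\mapsto X^*$ is antiunitary on $\mathfrak H$. Uniformly bounded families of operators act on $\mathfrak H$ from the left and from the right. Both actions of $U$ are unitary.

Hilbert--Schmidt norms can be computed column by column. For uniformly bounded $X_l$ and $K_l\in\K$,
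\begin{equation}\label{eq:col}
k^{1-d}\Big\|\sum_lX_l\Op(K_l)\Big\|_{HS}^2=\int_\Gamma\Big\|\sum_lX_lf_y^{K_l(y,\cdot)}\Big\|^2dS(y).
\end{equation}
The integrand is uniformly bounded. By Fatou's lemma, applied first in $k$ and then in $\eps$, limits in the above iterated sense at every regular $y$ may be integrated over $\Gamma$.

Let $\K_0\subset\K$ consist of the sums in which each $g_j$ has its Fourier transform in $C_c^\infty(B(0,1))$, where $B(0,1)\subset\R^d$. The function $\hat g_y$ is a constant times the integral of the Fourier transform of $g$ along $\nu(y)$. Hence the symbols of $\K_0$ vanish outside $H$. We regard $L^2(H)$ as a subspace of $L^2(\mathcal P)$.

\begin{lem}\label{lem:J}
The symbols of $\K$ are dense in $L^2(\mathcal P)$, and those of $\K_0$ are dense in $L^2(H)$. There is a linear isometry $J:L^2(\mathcal P)\to\mathfrak H$ with $J(\sigma_K)=\Op(K)$. It satisfies
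\begin{gather*}
J(b)^*=J(\bar b),\qquad \Op(K)J(b)=J(b)\Op(K)=J(\sigma_Kb),\\
\Phi(A)J(b)=J\big(\Phi(e^{-|\xi|^2/2})b\big).
\end{gather*}
\end{lem}

\begin{proof}
Let $b$ be orthogonal to all symbols of $\K$. Using a countable dense set of functions $g$, we see that for almost every $y$ the function $b(y,\cdot)$ is orthogonal to every $\hat g_y$. These include all of $C_c^\infty(T_y)$, so $b=0$. The argument for $\K_0$ is the same, with the unit ball of $T_y$ in place of $T_y$.

By \eqref{eq:col}, the norm of $\Op(K)$ in $\mathfrak H$ equals $\|\sigma_K\|_{L^2(\mathcal P)}$. This defines $J$. By \eqref{eq:col} and Lemma \ref{lem:local}(a),
\[
\|\Op(K)\Op(K_1)-\Op(K_2)\|_{\mathfrak H}=\|\sigma_K\sigma_{K_1}-\sigma_{K_2}\|_{L^2(\mathcal P)},
\]
and likewise with $\Phi(A)$ in place of $\Op(K)$. By density, this gives the two rules for left multiplication.

Put $K^\dagger(y,z):=\overline{K(y,-z)}$, so that $\sigma_{K^\dagger}=\overline{\sigma_K}$. The functions $\phi_j$ are uniformly continuous, so $\Op(K)^*-\Op(K^\dagger)$ tends to zero in operator norm and vanishes in $\mathfrak H$. This gives the rule for adjoints, and with it the rule for right multiplication.
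\end{proof}

\section{Propagation of a boundary source}\label{sec:prop}

The next lemma says that $U$ carries a wave emitted at $y$ to the part of the boundary visible from $y$. It is the only step in which we solve the Helmholtz equation.

\begin{lem}\label{lem:prop}
Let $y$ be regular, and let $f\sim_yG$, where $G$ vanishes outside $\{|\xi|<1\}$. Then
\[
\lim_{\eps\to0}\ \limsup_{k\to\infty}\ \|U_{k,\eps}f_k-s_yE_yG\|_{L^2(\Gamma)}=0 .
\]
\end{lem}

\begin{proof}
\emph{Step 1: reduction.} Call a compact set $C$ of directions \emph{admissible} if there are $\eps_0,r>0$ such that every $\omega\in C$ has the following properties:
\begin{itemize}
\item $\kappa_y(\omega)>\eps_0$ and $y+r\omega\notin\overline\Omega$;
\item the segment $\{y+s\omega:0<s\le r\}$ meets $\Gamma$ in exactly one point $x$, and this point satisfies $x\in V_y$ and $\kappa(x)>\eps_0$.
\end{itemize}
Apply (R1) at the first hitting point. It shows that almost every inward direction has these properties for some rational $\eps_0$ and $r$. By inner regularity, the indicators of admissible sets span a dense subspace of $L^2(\{|\xi|<1\})$. Since $U$ and $E_y$ are isometries, it suffices to treat $G=\mathbf 1_C$.

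Fix $\eps<\eps_0$. Choose a closed neighbourhood $C'$ of $C$ and $\delta>0$ such that, for $\omega\in C'$, we have $\kappa_y(\omega)>\eps_0$ and $y+s\omega\notin\overline\Omega$ whenever $r\le s\le r+\delta$. Let $r_0<r$ be given by (R1) for $\eps_0$. For a smooth function $F$ supported in the interior of $C'$, put
\[
u_0(z):=\int_{S^{d-1}}F(\omega)e^{i\omega\cdot z}\,d\omega .
\]
This function solves $\Delta u_0+u_0=0$. Together with its derivatives, it decays faster than any power of $|z|$, uniformly in directions that stay away from $\pm\operatorname{supp}F$. By stationary phase, uniformly in $\omega$,
\begin{equation}\label{eq:sp}
u_0(\rho\omega)=\Big(\frac{2\pi}{i\rho}\Big)^{\frac{d-1}2}e^{i\rho}F(\omega)+\Big(\frac{2\pi i}{\rho}\Big)^{\frac{d-1}2}e^{-i\rho}F(-\omega)+O(\rho^{-\frac{d+1}2}).
\end{equation}
The same expansion holds for $\nabla u_0$, with $i\omega F(\omega)$ in place of $F(\omega)$.

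\emph{Step 2: cutting the wave outside $\Omega$.} Choose three smooth cutoffs:
\begin{itemize}
\item $\psi_0(s)$ equals $1$ for $s\le r_0/2$ and $0$ for $s\ge r_0$;
\item $\psi_1(s)$ equals $1$ for $s\le r$ and $0$ for $s\ge r+\delta$;
\item $\chi(\omega)$ equals $1$ near $C'$ and $0$ near $-C'$.
\end{itemize}
Put
\[
\psi(y+s\omega):=\psi_0(s)+(1-\psi_0(s))\chi(\omega)\psi_1(s).
\]
Then $\psi=\psi_1$ in directions near $C'$, and $\psi=\psi_0$ in directions near $-C'$. By the choice of $\delta$ and $r_0$, the compact set $\overline\Omega\cap\operatorname{supp}\nabla\psi$ does not meet the double cone over $\pm C'$ with apex $y$.

Hence $\tilde u(x):=k^{(d-1)/2}\psi(x)u_0(k(x-y))$ satisfies $(\Delta+k^2)\tilde u=O(k^{-\infty})$ uniformly in $\Omega$. Extend this error by zero outside $\Omega$, and convolve it with the outgoing fundamental solution of $\Delta+k^2$. On bounded sets, this fundamental solution and its gradient are $O(k^d|x|^{1-d})$. So the convolution is $O(k^{-\infty})$ in $C^1(\overline\Omega)$. Subtracting it from $\tilde u$ gives $u\in\mathcal S_k$ whose boundary data agree with those of $\tilde u$ up to $O(k^{-\infty})$.

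\emph{Step 3: the boundary data.} Let $\vartheta$ be a smooth function on $\R^d$, homogeneous of degree zero for $|z|\ge2$. We require $\vartheta=1$ when $|z|\le1$ or $z/|z|\notin\pm C'$, and $\vartheta=0$ when $|z|\ge2$ and $z/|z|$ is near $\pm\operatorname{supp}F$. Then $g:=\vartheta u_0$ and $\vartheta\nabla u_0$ are Schwartz functions. By (R1), $\vartheta=1$ on $T_y$ and on $k\big((\Gamma\cap B(y,r_0))-y\big)$.

We use $g$ on $\Gamma\cap B(y,r_0)$, and \eqref{eq:sp} on the rest of $\Gamma$. There the second term of \eqref{eq:sp} is removed by $\psi$. Up to $o(1)$ in $L^2(\Gamma)$, we obtain
\begin{equation}\label{eq:data}
u|_\Gamma=f^g_y+s_yB_F,\qquad k^{-1}\partial_\nu u=f_y^{h}+i\kappa\,s_yB_F ,
\end{equation}
where $h:=\vartheta\,\nu(y)\cdot\nabla u_0$ and
\[
B_F(x):=(2\pi/i)^{\frac{d-1}2}|x-y|^{-\frac{d-1}2}F(\omega(x))\,\mathbf 1_{\{|x-y|<r\}} .
\]
Here (R3) was used to replace $\nu(x)$ by $\nu(y)$ in the term $f^h_y$. Note that $B_F$ vanishes on $\Gamma\cap B(y,r_0)$. Since $d\xi=\kappa_yd\omega$,
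\[
\hat g_y=(2\pi)^{d-1}F/\kappa_y,\qquad\hat h_y=-i\kappa_y\hat g_y .
\]

Insert \eqref{eq:data} into \eqref{eq:amp} and apply Lemma \ref{lem:local}. Near $y$, the operator $T$ acts as $\kappa_y$, because $\kappa_y>\eps$ on $C'$. On $s_yB_F$ it acts as $t:=\max\{\eps,|\kappa|\}$. Therefore
\begin{equation}\label{eq:apm}
a_+(u)=f^F+\frac{t-\kappa}{2\sqrt t}\,s_yB_F+o(1),\qquad a_-(u)=\frac{t+\kappa}{2\sqrt t}\,s_yB_F+o(1),
\end{equation}
where $f^F\sim_y(2\pi)^{d-1}F/\sqrt{\kappa_y}$.

\emph{Step 4: conclusion.} Let $F$ converge boundedly and pointwise everywhere to $(2\pi)^{1-d}\sqrt{\kappa_y}\,\mathbf 1_C$. Then $(2\pi)^{d-1}F/\sqrt{\kappa_y}\to\mathbf 1_C$ in $L^2$. By dominated convergence, $B_F$ converges in $L^2(\Gamma)$ to a function $B$ supported on
\[
\{x\in\Gamma:\omega(x)\in C,\ |x-y|<r\}.
\]
By admissibility, this set lies in $V_y$, and $t=\kappa$ on it. Comparing with \eqref{eq:E} gives $\sqrt\kappa\,B=E_y\mathbf 1_C$.

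Now $Ua_+(u)=a_-(u)$ and $U$ is unitary. In \eqref{eq:apm}, let $k\to\infty$ and then let $F$ converge. We get $\|Uf_k-s_yE_y\mathbf 1_C\|\to0$ for each fixed $\eps<\eps_0$.
\end{proof}

\section{Second moments of the scattering amplitudes}\label{sec:moments}

We first show that $U$ transports symbols along the billiard map.

\begin{lem}\label{lem:egorov}
For every $b\in L^2(H)$ we have $J(b)U=UJ(b\circ\beta)$ in $\mathfrak H$.
\end{lem}

\begin{proof}
Let $K,K_1,K_2\in\K_0$. Let $y$ be regular and put $G_l:=\sigma_{K_l}(y,\cdot)$. By Lemmas \ref{lem:prop} and \ref{lem:local}(b), in the iterated limit,
\[
\big\|\Op(K)Uf_y^{K_1(y,\cdot)}-Uf_y^{K_2(y,\cdot)}\big\|\to\big\|\sigma_K(x,\xi_y(x))E_yG_1-E_yG_2\big\| .
\]
If $x\in V_y$ and $\xi$ corresponds to $\omega(x)$, then $(x,\xi_y(x))=\beta(y,\xi)$. Since $E_y$ is an isometry, integration over $y$ in \eqref{eq:col} gives
\[
\|\Op(K)U\Op(K_1)-U\Op(K_2)\|_{\mathfrak H}=\|(\sigma_K\circ\beta)\sigma_{K_1}-\sigma_{K_2}\|_{L^2(H)} .
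\]
Let $\sigma_{K_2}$ tend to $(\sigma_K\circ\beta)\sigma_{K_1}$. By Lemma \ref{lem:J}, the vector
\[
Z:=J(\sigma_K)U-UJ(\sigma_K\circ\beta)
\]
satisfies $Z\Op(K_1)=0$ for all $K_1\in\K_0$. Hence
\[
\langle Z,UJ(\overline{\sigma_{K_1}})\rangle=\langle Z,UJ(\mathbf 1_H)\Op(K_1)^*\rangle=\langle Z\Op(K_1),UJ(\mathbf 1_H)\rangle=0 .
\]
By density, $Z$ is orthogonal to $UJ(L^2(H))$. Pythagoras' theorem gives
\[
\|\sigma_K\|^2=\|Z\|^2+\|\sigma_K\circ\beta\|^2 .
\]
As $\beta$ preserves the measure, $Z=0$. The case of a general $b$ follows by density.
\end{proof}

The following proposition is our counterpart of \cite[Theorem 1.4]{BSS}. All channels carry equal weight. Moreover, the amplitude of a channel is uncorrelated with its $m$-th scattered amplitude, unless the orbit closes after $m$ steps.

\begin{prop}\label{prop:moments}
For each $m\in\mathbb Z$ there is $w_m\in L^\infty(H)$ such that
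\begin{equation}\label{eq:w}
\langle U^mJ(b),J(c)\rangle=\int_Hw_m\,b\,\bar c\qquad\text{for all }b,c\in L^\infty(H).
\end{equation}
We have $w_0=1$, and $w_m=0$ almost everywhere on $\{z:\beta^mz\ne z\}$.
\end{prop}

\begin{proof}
By the Riesz representation theorem, there is $w_m\in L^2(H)$ with $\langle U^mJ(\mathbf 1_H),J(c)\rangle=\int w_m\bar c$ for all $c\in L^2(H)$. For $K\in\K_0$, Lemma \ref{lem:J} gives
\begin{align*}
\langle U^mJ(\sigma_K),J(c)\rangle&=\langle U^mJ(\mathbf 1_H)\Op(K),J(c)\rangle\\
&=\langle U^mJ(\mathbf 1_H),J(c\,\overline{\sigma_K})\rangle=\int_Hw_m\sigma_K\bar c .
\end{align*}
For bounded $c$, density gives \eqref{eq:w}. Taking indicators for $b=c$ shows that $|w_m|\le1$. Since $J$ is an isometry, $w_0=1$.

By Lemma \ref{lem:egorov} and the antiunitarity of $X\mapsto X^*$,
\[
\int_Hw_m\,(b\circ\beta^m)\,\bar c=\langle J(b)U^m,J(c)\rangle=\langle U^mJ(\bar c),J(\bar b)\rangle=\int_Hw_m\,b\,\bar c .
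\]
Thus $w_m\cdot(b\circ\beta^m-b)=0$ almost everywhere, for every bounded $b$. Applying this to a countable family of functions $b$ which separates the points of $H$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $\ell:=\liminf_{k\to\infty}k^{1-d}\D(k^2)$. We may assume $\ell<\infty$. In Subsection \ref{sub:avg}, choose the sequence $k_j$ so that it realizes this lower limit.

\emph{The distribution of eigenphases.} Let $\varphi(e^{i\theta})=\sum_m\varphi_me^{im\theta}$ be a nonnegative trigonometric polynomial. For every measurable $E\subset H$, \eqref{eq:w} gives
\[
\int_E\sum_m\varphi_mw_m=\langle\varphi(U)J(\mathbf 1_E),J(\mathbf 1_E)\rangle\ge0 .
\]
Using a countable family of polynomials, we see that $(w_m(z))_{m\in\mathbb Z}$ is positive definite for almost every $z\in H$. By Herglotz's theorem, there is a probability measure $\rho_z$ on the unit circle with $\int e^{im\theta}d\rho_z=w_m(z)$ for all $m$. By uniform approximation, for every continuous $\varphi$ and every $b\in L^\infty(H)$,
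\begin{equation}\label{eq:rho}
\langle\varphi(U)J(b),J(b)\rangle=\int_H|b(z)|^2\Big(\int\varphi\,d\rho_z\Big)dz .
\end{equation}

Let $I$ be the open upper half circle. If $z$ is not periodic, then Proposition \ref{prop:moments} shows that $\rho_z$ is uniform, so $\rho_z(I)=\frac12$.

If $z$ has minimal period $r$, then $w_m(z)=0$ unless $r$ divides $m$. Hence $\rho_z$ is invariant under rotation by $2\pi/r$. Among any $r$ equally spaced points of the circle, at least $\lfloor(r-1)/2\rfloor$ lie in $I$. By \eqref{eq:short} we have $r\ge3$, and so
\begin{equation}\label{eq:quarter}
\rho_z(I)\ge\frac{\lfloor(r-1)/2\rfloor}{r}\ge\frac14 .
\end{equation}

\emph{Counting.} Let $p:\R\to[0,1]$ be continuous and vanish on $(-\infty,e^{-1/2}]$. Put $P:=p(A)$ and $b:=p(e^{-|\xi|^2/2})$. Then $b$ vanishes outside $H$. Writing $P=\Phi(A)A$ with $\Phi(s)=p(s)/s$, Lemma \ref{lem:J} shows that $P=J(b)$ in $\mathfrak H$.

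Let $\varphi$ be continuous with $0\le\varphi\le\mathbf 1_I$. Since $\|P\|\le1$, Lemma \ref{lem:U} gives, for every $k$ and $\eps$,
\[
\D(k^2)\ge\operatorname{rank}\Pi\ge\tr\big(P\varphi(U)P\big).
\]
Multiply by $k^{1-d}$, apply $\Lim$, and use \eqref{eq:rho}. This gives
\[
\ell\ge\int_H|b(z)|^2\Big(\int\varphi\,d\rho_z\Big)dz .
\]
Now let $\varphi$ increase to $\mathbf 1_I$ and $b$ increase to $\mathbf 1_H$. By monotone convergence and \eqref{eq:quarter},
\[
\ell\ge\int_H\rho_z(I)\,dz\ge|H|\Big(\frac{1-\varpi}2+\frac\varpi4\Big).
\]
Since $W(k^2)=\frac12|H|k^{d-1}$, this is \eqref{eq:main}.

Finally, Filonov's theorem \cite{Fi} states that $\mu_{n+1}<\lambda_n$ for all $n$ when $d\ge2$. Together with $\mu_1=0$, it gives $\D(\lambda)\ge1$ for all $\lambda>0$. This covers any bounded range of $\lambda$, and the last assertion of the theorem follows. \qed

\begin{rem}
The bound \eqref{eq:main} remains true if the Neumann condition is replaced by $\partial_\nu u+\sigma u=0$, for any fixed real $\sigma\in L^\infty(\Gamma)$. Indeed, we may take $\varphi$ supported in $\delta\le\theta\le\pi-\delta$. On the corresponding spectral subspace, $q(u)\le-2k\sin\delta\,\|a_+\|^2$, while $\|u\|^2_{L^2(\Gamma)}\le4\eps^{-1}\|a_+\|^2$. So the Robin form is negative definite on this subspace for large $k$, and the proof of Lemma \ref{lem:U} applies to it.
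\end{rem}

\section{Proof of Theorems \ref{thm:index} and \ref{thm:sharp}}\label{sec:cor}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Weyl's law $\sqrt{\lambda_n}\sim2\pi(n/(v_d|\Omega|))^{1/d}$ gives
\[
W(\lambda_n)\sim2c_d\,\iota(\Omega)\,n^{1-1/d},\qquad\iota(\Omega):=\frac{|\Gamma|}{d\,v_d^{1/d}|\Omega|^{1-1/d}} .
\]
By Theorem \ref{thm:main},
\[
\liminf_{n\to\infty}\frac{\D(\lambda_n)}{n^{1-1/d}}\ge(2-\varpi)\,\iota(\Omega)\,c_d .
\]
If $\Omega$ is not a ball, then $\iota(\Omega)>1$ by the isoperimetric inequality. For a ball, $\iota=1$ and $\varpi=0$, because the angle of incidence of a periodic orbit is a rational multiple of $\pi$. In both cases $\D(\lambda_n)\ge c_dn^{1-1/d}$ for large $n$. By the definition of $\D$, at least $n+\D(\lambda_n)$ Neumann eigenvalues lie strictly below $\lambda_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Brown \cite{Br} proved (see also \cite{FL}) that the Neumann $(+)$ and Dirichlet $(-)$ heat traces of a bounded Lipschitz domain are
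\[
(4\pi t)^{-d/2}\Big(|\Omega|\pm\tfrac12\sqrt{\pi t}\,|\Gamma|+o(\sqrt t)\Big),\qquad t\to0^+ .
\]
Their difference equals $t\int_0^\infty e^{-t\lambda}\D(\lambda)\,d\lambda$. On the other hand,
\[
t\int_0^\infty e^{-t\lambda}W(\lambda)\,d\lambda=\tfrac12(4\pi t)^{-\frac{d-1}2}|\Gamma| .
\]
Hence
\begin{equation}\label{eq:heat}
t\int_0^\infty e^{-t\lambda}\big(\D(\lambda)-W(\lambda)\big)\,d\lambda=o(t^{-\frac{d-1}2}).
\end{equation}
This rules out $\liminf\D/W>1$.

If $\varpi=0$, then Theorem \ref{thm:main} gives $\liminf\D/W=1$. So for each $\delta>0$ we have $|\D-W|\le\D-W+2\delta W$ for all large $\lambda$. It follows that \eqref{eq:heat} also holds with $|\D-W|$ in place of $\D-W$. Taking $t=1/\Lambda$ gives \eqref{eq:L1}.
\end{proof}

\section{Discussion and open questions}\label{sec:disc}

\subsection*{The constant}
On a metric graph, averaging over the energy removes the oscillating terms of the counting function \cite{BSS}. At a fixed energy these terms are the moments $w_m$, which may survive on periodic orbits. The Euclidean geometry enters through \eqref{eq:short}, which removes the first two of them. By \eqref{eq:quarter}, the worst case is period four. If the orbits of period four have measure zero, the proof gives $\liminf\D/W\ge\frac23$. Since $I$ contains $\lfloor(r-1)/2\rfloor$ of $r$ equally spaced points in the worst case, improving on \eqref{eq:quarter} would require more information about periodic families.

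\subsection*{Low eigenvalues}
Our argument is asymptotic, and $n_0(\Omega)$ in Theorem \ref{thm:index} is not effective. We do not prove that $\mu_{n+d}\le\lambda_n$ for all $n$. It would be interesting to know whether some constant $c>0$, depending only on $d$, gives $\mu_{n+\lfloor cn^{1-1/d}\rfloor}\le\lambda_n$ for all domains and all $n$.

\subsection*{Upper bounds}
When $\varpi=0$, Theorem \ref{thm:sharp} implies that $\D(\lambda)/W(\lambda)\to1$ outside a set of energies of density zero. We do not know whether this exceptional set can be removed for Lipschitz domains. Doing so would require control of $U$ on the evanescent channels $|\xi|>1$, which the lower bound never uses.

\end{document}
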